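\documentclass[oneside]{amsart}
\usepackage{amssymb, amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{example}{Example}[section]

\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\R}{{\mathcal R}}
\newcommand{\I}{{\mathcal I}}
\newcommand{\hI}{\widehat{\mathcal I}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\n}{{\mathfrak n}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title[FORMAL FIRST INTEGRALS]
{FORMAL FIRST INTEGRALS \\ AND CODIMENSION TWO FOLIATIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A germ of holomorphic foliation of codimension two with two
independent formal first integrals has two independent holomorphic
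first integrals. This extends a theorem of Mattei and Moussu, with no
hypothesis on the singularities. We also show that the corresponding
statement is false in every codimension greater than two.
\end{abstract}

\maketitle

\section{Introduction}

Let $\F$ be a germ of singular holomorphic foliation of codimension
$q$ on $(\C^n,0)$, with $0<q<n$. Write $\OO$ and $\hO$ for the rings of
convergent and formal power series in $n$ variables. A {\bf formal
first integral} of $\F$ is an element of $\hO$ killed by every vector
field tangent to $\F$. These series form a ring $\hI$, and
$\I=\hI\cap\OO$ is the ring of {\bf holomorphic first integrals}.
Series $f_1,\dots,f_k$ are {\bf independent} if
$df_1\wedge\dots\wedge df_k\neq0$. The foliation is {\bf completely
integrable} if $\I$ contains $q$ independent elements, and {\bf
formally completely integrable} if $\hI$ does.

For $q=1$ the two notions coincide. By a theorem of Mattei and Moussu
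\cite{M-M}, if $\hI\neq\C$ then there is a {\it convergent} $f$ such
that $\hI=\C[[f]]$ and $\I=\C\{f\}$. For arbitrary $q$, the basic
convergence result is due to Malgrange \cite{Mal}. It applies when $\F$
is defined by $q$ holomorphic $1$-forms which generate the same
$\hO$-module as $df_1,\dots,df_q$, and whose exterior product vanishes
only in codimension at least two.

Our subject is the remaining question: with no assumption on the
singularities, is a formally completely integrable foliation completely
integrable? The problem of extending the theorem of Mattei and Moussu
to vector fields on $(\C^3,0)$ was raised by Cerveau. Belotto da Silva,
Klime\v s, Rebelo and Reis \cite{BKRR} showed that {\it one} formal
first integral does not suffice there. As far as we know, the case of
{\it two} has remained open. Two examples illustrate the situation.

\begin{example}\label{ex1} {\rm
Let $e(x)$ be the divergent series solving $x^2e'=e-x$. In the formal
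coordinates $x$, $y_1=y-e(x)$, $z$, the vector field
$$x^2\partial_x+(y-x)\partial_y-z\partial_z$$
becomes $x^2\partial_x+y_1\partial_{y_1}-z\partial_z$. Thus
$\hI=\C[[y_1z]]$. No nonzero convergent series is divisible by $y_1$,
so $\I=\C$.}
\end{example}

\begin{example}\label{ex2} {\rm
The first integrals of $x\partial_x+y\partial_y-2z\partial_z$ are the
series in $x^2z$, $xyz$, $y^2z$. They are the functions on a quadratic
cone, so the natural target of the first integrals may be singular.
The whole plane $\{z=0\}$ is sent to the vertex, and Malgrange's
hypothesis fails for every pair of first integrals. After blowing up
the $z$-axis, however, we get a map with one-dimensional fibres, given
in a chart by $(y/x,\,x^2z)$. Its target is the resolution of the
cone.}
\end{example}

We shall prove that the picture of Example \ref{ex2} is the general one
in codimension two. Denote by $\n\subset\hI$ the ideal of formal first
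integrals vanishing at $0$.

\begin{theorem}\label{thm1}
Let $\F$ be a formally completely integrable germ of holomorphic
foliation of codimension $q$ on $(\C^n,0)$. Suppose that $q=2$, or that
$\dim\hO/\n\hO\le n-q$. Then there exist a normal analytic germ $(S,0)$
of dimension $q$ and a holomorphic map $\varphi:(\C^n,0)\to(S,0)$, of
generic rank $q$, such that:
\begin{enumerate}
\item[(i)] $\hI=\varphi^*\hO_{S,0}$;
\item[(ii)] $\I=\varphi^*\OO_{S,0}$.
\end{enumerate}
In particular $\F$ is completely integrable, and each formal first
integral agrees to any given order with a holomorphic one.
\end{theorem}

Thus a holomorphic vector field on $(\C^3,0)$ with two independent
formal first integrals has two independent holomorphic ones. Taking
real and imaginary parts gives the same statement for real analytic
vector fields on $({\mathbb R}^3,0)$. For $q=1$ the condition on $\n$
is automatic, and we recover the theorem of Mattei and Moussu.

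The restriction on $q$ cannot be removed.

\begin{theorem}\label{thm2}
For every $n\ge4$ there is a germ of holomorphic vector field on
$(\C^n,0)$ which has $n-1$ independent formal first integrals and no
nonconstant holomorphic first integral.
\end{theorem}

Pulling back by a linear projection gives such foliations whenever
$3\le q<n$. So the answer to the question above is positive exactly for
$q\le2$. The same threshold occurs in Zariski's form of Hilbert's
fourteenth problem \cite{Zar}, \cite{Ree}.

The idea of the proof comes from Brunella's work on singular Levi-flat
sets \cite{Br1}, which builds on Diederich and Fornaess \cite{D-F}; see
also \cite{Br2} for first integrals in codimension one. Brunella
replaces a foliation by an analytic subset of a product, doubly fibred
by the leaves, which still exists over the singular points. He then
returns to one factor by studying the dimension of the fibres and
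applying Remmert's Rank Theorem. In his setting that subset is the
complexification of a real analytic set. We have no real analytic set,
but the formal first integrals define a formal subset of the product,
and Gabrielov's theorem \cite{Gab} shows that the relevant part of it
converges.

As pointed out in \cite{Br1}, the obstacle beyond codimension one is
the contraction of divisors. In codimension two we remove it by a
formal blow-up, which turns out to be convergent too.

\section{Lifting to the product}

Here we construct the analytic subset of the product, and we state the
Proposition which controls its fibres. Until Section 5, $\F$ is
formally completely integrable and $f_1,\dots,f_q\in\n$ are
independent. We denote by $X$ a small ball around $0\in\C^n$, to be
shrunk when necessary, and by $\m$ the maximal ideal of $\OO$.

Analytic germs are reduced. An identity between formal series on a germ
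means an identity in its completed local ring. This ring is a domain if
the germ is irreducible. A holomorphic map between irreducible germs is
{\bf dominant} if its generic rank is the dimension of the target. It
then induces an injection of completed local rings.

We use Gabrielov's Rank Theorem in the following form.

\begin{lemma}\label{gab}
Let $W$ be an irreducible germ, and let $\xi:W\to(\C^N,0)$ be a
holomorphic map of generic rank at least $r$. Let
${\mathfrak p}\subset\hO_{\C^N,0}$ be the prime ideal of series $g$
with $g\circ\xi=0$, and suppose that
$\dim\hO_{\C^N,0}/{\mathfrak p}\le r$. Then $\xi(W)$ is contained in an
irreducible analytic germ of dimension $r$ whose ideal generates
${\mathfrak p}$.
\end{lemma}

\begin{proof}
Passing to a point of a resolution, we may suppose $W$ smooth. Let
$r_1$ be the generic rank, $r_2$ the dimension of
$\hO_{\C^N,0}/{\mathfrak p}$, and $r_3$ the dimension of the smallest
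analytic germ $A$ containing the image. One always has
$r_1\le r_2\le r_3$. Gabrielov's theorem (\cite{Gab}, see also
\cite{BCR}) says that $r_1=r_2$ implies $r_2=r_3$. So $\dim A=r$. The
ideal of $A$ generates a formal prime ideal of dimension $r$ contained
in ${\mathfrak p}$, hence equal to it.
\end{proof}

Fix generically independent holomorphic vector fields
$V_1,\dots,V_{n-q}$ tangent to $\F$, and set
$$\psi(x,s)=\exp(s_1V_1+\dots+s_{n-q}V_{n-q})(x).$$
The Lie series shows that $g(\psi(x,s))=g(x)$ for all $g\in\hI$. Call a
holomorphic map $\xi=(\xi_1,\xi_2)$ from an irreducible germ to
$(X\times X,0)$ {\bf admissible} if $\xi_1$ and $\xi_2$ are dominant
and
$$g\circ\xi_1=g\circ\xi_2\qquad\text{for all }g\in\hI.$$

\begin{lemma}\label{rel}
There is an analytic germ $\R\subset(X\times X,0)$, of pure dimension
$2n-q$, which contains the image of every admissible map, and such that
the inclusion of each of its irreducible components is admissible.
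\end{lemma}

\begin{proof}
If $\xi$ is admissible, so is
$$\xi'(w,s)=\big(\xi_1(w),\psi(\xi_2(w),s)\big),$$
and the generic rank of $\xi'$ is at least $n+(n-q)$. Let
${\mathfrak p}$ be the formal ideal of $\xi'$. It contains the $q$
series $f_j(x)-f_j(x')$. Since $\xi_1$ is dominant, some $q\times q$
minor of their Jacobian matrix is not in ${\mathfrak p}$. So these
series are part of a regular system of parameters at ${\mathfrak p}$,
and ${\mathfrak p}$ has height at least $q$.

By Lemma \ref{gab}, ${\mathfrak p}$ is generated by the ideal of an
irreducible analytic germ $A$ of dimension $2n-q$, which contains the
image of $\xi$. The inclusion of $A$ is admissible. Moreover
${\mathfrak p}$ has height exactly $q$, so it is a minimal prime of the
ideal generated by the $f_j(x)-f_j(x')$. Thus only finitely many germs
$A$ occur, and we take their union.
\end{proof}

The set $\R$ is symmetric. It contains the diagonal and, more
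generally, the pairs $(x,\psi(x,s))$. We choose a representative on all
of whose components both projections have generic rank $n$. The generic
fibres have dimension $n-q$ and contain the local leaves. The fibre
over $0$ may be larger, as in Example \ref{ex2}.

Let $b:Y\to X$ be a proper modification, with $Y$ normal, and put
$K=b^{-1}(0)$. Let $\R_Y\subset Y\times Y$ be the strict transform of
$\R$: the closure of the part of $\R$ over which $b\times b$ is an
isomorphism. We say that $Y$ is a {\bf good model} if the fibres of the
first projection $\R_Y\to Y$ have dimension at most $n-q$ at every
point of $\R_Y\cap(K\times K)$.

All elements of $\n$ vanish on the fibre of $\R$ over $0$. Hence $X$
itself is a good model if $\dim\hO/\n\hO\le n-q$. The other case of
Theorem \ref{thm1} requires the next result, proved in Section 4. Let
$B\subset\C^2\times\PP^1$ be the blow-up of $\C^2$ at the origin.

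\begin{proposition}\label{flat}
Suppose that $q=2$ and $\dim\hO/\n\hO=n-1$. Then there exist
$h_1,h_2\in\n$ and a proper modification $b:Y\to X$, with $Y$ normal
and $K=b^{-1}(0)$ a connected curve, such that:
\begin{enumerate}
\item[(i)] for every $y\in K$ the ideal $(h_1,h_2)\hO_{Y,y}$ is
principal and nonzero, so that $h=(h_1,h_2)$ lifts to a formal map
$\pi$ from $(Y,y)$ to $B$;
\item[(ii)] the fibre of $\pi$ through $y$ has dimension at most $n-2$;
\item[(iii)] the map $y\mapsto\pi(y)$ from $K$ to the exceptional line
has finite fibres.
\end{enumerate}
\end{proposition}

This $Y$ is a good model. Indeed, let $A$ be an irreducible component
of the germ of $\R_Y$ at $(y,y')\in K\times K$, with projections
$p_1,p_2$. In the domain $\hO_A$ we have
$h\circ b\circ p_1=h\circ b\circ p_2\neq0$. Therefore
\begin{equation}\label{pi}
\pi\circ p_1=\pi\circ p_2\qquad\text{on }A.
\end{equation}
The fibre of $A$ over $y$ is thus formally contained in the fibre of
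$\pi$ through $y'$, and (ii) applies.

\section{The space of leaves}

We now deduce Theorem \ref{thm1} from Proposition \ref{flat}. We need
two theorems of Remmert \cite[Ch. V]{Loj}, concerning a holomorphic map
whose source has pure dimension $m$ and whose fibres have pure
dimension $m-k$. By the Rank Theorem, each point has arbitrarily small
neighbourhoods whose images are locally analytic of dimension $k$. By
the Open Mapping Theorem, the map is open if the target is normal of
pure dimension $k$.

The construction of the quotient below is a case of the theory of open
analytic equivalence relations \cite{Kau}. We give it in full because
we also need its formal counterpart.

\begin{proposition}\label{quot}
Let $Y$ be a good model. There exist a neighbourhood $U$ of $K$, a
normal complex space $\Sigma$ of dimension $q$, and an open holomorphic
surjection $\sigma:U\to\Sigma$, such that:
\begin{enumerate}
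\item[(i)] $\sigma(y)=\sigma(y')$ if and only if $(y,y')\in\R_Y$;
\item[(ii)] for $g\in\hI$ and $e\in\sigma(K)$ there is
$g_e\in\hO_{\Sigma,e}$ with $g\circ b=g_e\circ\sigma$ at every point of
$K\cap\sigma^{-1}(e)$. If $g$ converges, so does $g_e$.
\end{enumerate}
\end{proposition}

\begin{proof}
We take for $U$ the preimage of a small ball, and we restrict $\R_Y$ to
$U\times U$. By semicontinuity and the compactness of $K\times K$, all
fibres of the two projections $\R_Y\to U$ have pure dimension $n-q$.
These projections are therefore open.

The relation $\R_Y$ is reflexive and symmetric. To prove transitivity,
consider
$$\R^{(2)}=\{(y_1,y_2,y_3)\ \vert\ (y_1,y_2)\in\R_Y,\
(y_2,y_3)\in\R_Y\}.$$
Its three projections to $U$ are open, because openness is preserved by
base change. If $W$ is an irreducible component of its germ at a point
of $K^3$, then $(b(y_1),b(y_3))$ is an admissible map on $W$. By Lemma
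\ref{rel} this map takes values in $\R$. Hence $(y_1,y_3)\in\R_Y$ on a
dense subset of $W$, and so on all of $W$. As $K^3$ is compact, $\R_Y$
is an equivalence relation once $U$ is small enough. It is open and has
closed graph, so $\Sigma=U/\R_Y$ is Hausdorff.

We next construct charts. Given $y\in U$, choose $n-q$ holomorphic
functions near $y$ whose zero set $\Lambda$ meets the class of $y$ only
at $y$. Set
$$\Gamma=\R_Y\cap(U\times\Lambda).$$
For suitable neighbourhoods $U_1,U_2$ of $y$, with $U_1$ connected, the
projection $\Gamma\cap(U_1\times U_2)\to U_1$ is finite. All components
of $\Gamma$ have dimension at least $n$, so this is a branched
covering, say of degree $k$. Embed $U_2$ in some $\C^M$. Since $U_1$ is
normal, the fibres of the covering define a holomorphic map
$$\sigma_y:U_1\to{\rm Sym}^k(\C^M).$$

Two points with the same image are equivalent. Conversely, two
equivalent points outside the branch locus have the same image. Such
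pairs are dense in $\R_Y\cap(U_1\times U_1)$, so the converse holds
everywhere. The fibres of $\sigma_y$ thus have pure dimension $n-q$.
After shrinking $U_1$, its image is locally analytic of dimension $q$.
Lift $\sigma_y$ to the normalisation of this image. The lift is open,
and by the same density argument its fibres are still the classes. It
identifies $U_1/\R_Y$ with a normal complex space.

The germ $(\Lambda,y)$ is a branched covering of this space. Averaging
over its sheets shows that a continuous function on the chart is
holomorphic if its pull-back to $U$ is holomorphic. Hence the charts
are compatible, and (i) is proved.

For (ii), fix $y\in K$ over $e$, and take $\Lambda$ as above. The
average over the sheets is an $\OO_{\Sigma,e}$-linear map
$$\Tr:\OO_{\Lambda,y}\to\OO_{\Sigma,e}.$$
It extends to the completions, and we put
$g_e=\Tr(g\circ b\vert_\Lambda)$. Let $y'\in K$ be any point over $e$.
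The germ of $\Gamma$ at $(y',y)$ is the pull-back of the covering
$\Lambda\to\Sigma$ to $(Y,y')$. Its averaging operator satisfies
$\Tr_\Gamma(a\circ p_2)=(\Tr a)\circ\sigma$ for convergent $a$, and by
continuity for formal $a$. Apply $\Tr_\Gamma$ to the identity
$g\circ b\circ p_1=g\circ b\circ p_2$. We obtain
$g\circ b=g_e\circ\sigma$ at $y'$.
\end{proof}

Since $\R$ contains the pairs $(x,\psi(x,s))$, the map $\sigma$ is
constant along the leaves. If $\dim\hO/\n\hO\le n-q$, we take $Y=X$,
$S=\Sigma$, $\varphi=\sigma$, and Theorem \ref{thm1} follows.

Suppose from now on that $q=2$ and that $Y$ is given by Proposition
\ref{flat}. By \eqref{pi}, equivalent points of $K$ have the same image
under $\pi$. So $\sigma\vert_K$ is finite, and $E=\sigma(K)$ is a
compact connected curve in the normal surface $\Sigma$. We want to
contract it. Let $r:\widetilde\Sigma\to\Sigma$ be a resolution, and let
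$\widetilde E=r^{-1}(E)$, with irreducible components $E_i$. A {\bf
formal function along} $\widetilde E$ is an element of
$$\varprojlim_k H^0\big(\widetilde\Sigma,
\OO_{\widetilde\Sigma}/\OO_{\widetilde\Sigma}(-k\widetilde E)\big).$$

\begin{lemma}\label{along}
For every $g\in\hI$ there is a formal function $\widetilde g$ along
$\widetilde E$ whose expansion at each point over $e\in E$ is
$g_e\circ r$.
\end{lemma}

\begin{proof}
Because $\sigma\vert_K$ is finite, the sheaves
$${\mathcal C}_N=\sigma_*(\OO_U/\m^N\OO_U),\qquad
{\mathfrak a}_N=\ker(\OO_\Sigma\to{\mathcal C}_N)$$
are coherent. The series $g$ gives a global section of
${\mathcal C}_N$. By Proposition \ref{quot}(ii), its class in the
cokernel of $\OO_\Sigma\to{\mathcal C}_N$ vanishes in every completed
stalk, and hence vanishes. So $g$ defines compatible sections of the
sheaves $\OO_\Sigma/{\mathfrak a}_N$, with expansions $g_e$.

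It remains to see that the order $\nu_{i,N}$ of
${\mathfrak a}_N\OO_{\widetilde\Sigma}$ along $E_i$ tends to infinity
with $N$. Outside a countable subset of $E_i$, all these ideals are
locally powers of the ideal of $E_i$. Take a disc transverse to $E_i$
at such a point. After a ramified reparametrisation, of some order $k$,
its image in $\Sigma$ lifts to a slice $\Lambda$, as a curve through a
point of $K$. The elements of ${\mathfrak a}_N$ vanish to order at
least $N$ on this curve. Thus $k\,\nu_{i,N}\ge N$.
\end{proof}

\begin{lemma}\label{neg}
The intersection matrix of $\widetilde E$ is negative definite.
\end{lemma}

\begin{proof}
Let $\nu_i$ be the smaller of the orders of $\widetilde h_1$ and
$\widetilde h_2$ along $E_i$. Then $0<\nu_i<\infty$. Put
$Z=\sum\nu_iE_i$. A general linear combination $g$ of $h_1,h_2$ gives a
section of $\OO(-Z)\vert_{\widetilde E}$ which is nonzero on each
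$E_i$. Hence $Z\cdot E_i\le0$ for all $i$. Since $\widetilde E$ is
connected, it suffices by Zariski's lemma to show that one of these
inequalities is strict.

Otherwise the section defined by $g$ has no zero on $\widetilde E$, and
every other section is a constant multiple of it. So there is a linear
combination $g'$ of $h_1,h_2$, with coefficients not both zero, such
that $\widetilde g'/\widetilde g$ is regular and vanishes on
$\widetilde E$.

By Proposition \ref{flat}(iii), there is $y\in K$ at which each of $g$
and $g'$ generates $(h_1,h_2)\hO_{Y,y}$. Take a holomorphic arc
$\gamma$ through $y$ with $g\circ b\circ\gamma\neq0$. Then $g$ and $g'$
have the same order on $\gamma$. But $\sigma\circ\gamma$ lifts to an
arc through a point of $\widetilde E$, on which $\widetilde g'$ has
larger order than $\widetilde g$. This is a contradiction.
\end{proof}

By Grauert's criterion \cite{Gra}, a neighbourhood of $\widetilde E$
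has a proper modification onto a normal surface germ $(S,0)$ which
contracts exactly $\widetilde E$. By normality it factors through a map
$\kappa:(\Sigma,E)\to(S,0)$. Again by normality, $\kappa\circ\sigma$
descends to a holomorphic map
$$\varphi:(\C^n,0)\to(S,0).$$
It has generic rank two and is constant along the leaves. Hence
$\varphi^*\hO_{S,0}\subset\hI$ and $\varphi^*\OO_{S,0}\subset\I$.

Conversely, let $g\in\hI$. The theorem on formal functions \cite{B-S}
identifies the formal functions along $\widetilde E$ with $\hO_{S,0}$.
So $\widetilde g$ comes from some $G\in\hO_{S,0}$. Since $r$ and $b$
are dominant at each point, we get first $g_e=G\circ\kappa$ and then
$g=G\circ\varphi$. If $g$ converges, the germs $g_e$ converge. They
glue to a holomorphic function near $E$, because $\sigma$ is open, and
so $G$ converges. This proves Theorem \ref{thm1}.

\section{Convergence of a formal blow-up}

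We turn to Proposition \ref{flat}. We first construct the modification
over $\Spec\hO$, which is elementary. We then show that it is the
normalised blow-up of a convergent ideal.

Let $T$ be one of the finitely many prime divisors of $\Spec\hO$
contained in $\{f_1=f_2=0\}$, and let $v_T$ be its valuation. Through
$f=(f_1,f_2)$, this valuation has a centre on every surface obtained
from $\C^2$ by point blow-ups over the origin. Suppose the centre is a
closed point, with local coordinates $z_1,z_2$. The order along $T$ of
the pull-back of $dz_1\wedge dz_2$ is a nonnegative integer, since
$f_1,f_2$ are independent. Blow up the point. If the new centre is
again a closed point, we may suppose its coordinates to be $z_1$ and
$z_2/z_1-c$, and that integer drops by $v_T(z_1)>0$. Hence, after
finitely many blow-ups, every $v_T$ is centred on an exceptional curve.

The surface so obtained is the blow-up of an ideal supported at
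$0\in\C^2$. Let $P,Q$ be two general linear combinations of its
generators. They have an isolated common zero at $0$, and $P/Q$ is
nonconstant on every exceptional curve. Put
$$h_1=P(f_1,f_2),\qquad h_2=Q(f_1,f_2).$$
The prime divisors contained in $\{h_1=h_2=0\}$ are the same $T$ as
before, and $h_1/h_2$ is nonconstant on each of them.

The blow-up of $(h_1,h_2)$ is a closed subscheme of
$\Spec\hO\times\PP^1$, and it maps to $B$. Its fibre over a point of
the exceptional line embeds in $\{h_1=h_2=0\}$. This fibre contains no
$T$: the blow-up is an isomorphism at the generic point of $T$, where
$h_1/h_2$ is nonconstant. So the fibre has dimension at most $n-2$.

Let $\widehat Y$ be the normalisation of this blow-up,
$\pi:\widehat Y\to B$ the induced map, and $K$ the fibre of
$\widehat Y$ over the closed point. Normalisation is finite, so the
properties (i), (ii), (iii) hold on $\widehat Y$. By Zariski's Main
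Theorem, $K$ is connected. If it were a point, then
$\widehat Y=\Spec\hO$. Local coordinates of $B$ would then give two
elements of $\n$ with a zero set of dimension at most $n-2$, against
our hypothesis. Thus $K$ is a connected curve.

The ideal $(h_1,h_2)$ need not be generated by convergent series. We
shall replace it by another ideal with the same normalised blow-up.

\begin{lemma}\label{ideal}
For every irreducible component $C$ of $K$ there is an ideal
$J_C\subset\OO$ such that $J_C\OO_{\widehat Y}$ is invertible, and the
resulting map from $\widehat Y$ to the blow-up of $J_C\hO$ does not
contract $C$.
\end{lemma}

\begin{proof}
We shall take a convergent family of arcs whose lifts end on $C$, and
saturate it by $\F$. The ideal $J_C$ will be the base ideal of the
family of hypersurfaces so obtained.

{\it The arcs.} Choose a prime divisor, on a normal projective
modification of $\widehat Y$, which maps onto $C$. Its valuation $v$ is
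positive on $\m$, and its residue field has transcendence degree $n-1$
over $\C$. Take $n-1$ fractions of elements of $\hO$ whose residues are
algebraically independent. Truncating numerators and denominators at a
high order does not change the residues, so we may take rational
functions. Let $X'\to\C^n$ be a normal projective algebraic
modification on which these are morphisms to $\PP^1$. The centre of $v$
on $X'$ is then a divisor $D$ over $0$. After base change to $\hO$, the
birational map from $X'$ to $\widehat Y$ is regular at the general
point of $D$, and sends $D$ dominantly to $C$.

Take a general point of $D$. There $X'$ and $D$ are smooth, and
$h_1/h_2$ is regular, with nonzero differential along $D$. If $t$ is a
local equation of $D$, then $h_2$ is a power of $t$ times a unit. The
same is true of some coefficient of $V_1\wedge\dots\wedge V_{n-2}$.
Restricting to a suitable analytic coordinate plane, we get a
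holomorphic germ
$$\tau:(\C^2,0)\to(\C^n,0),\qquad\tau(0,c)=0,$$
in variables $(t,c)$, with the following properties. It has a formal
lift to $\widehat Y$ which sends $\{t=0\}$ into $C$. The fields $V_j$
are generically independent along $\tau$. Finally,
$$h_2\circ\tau=t^m\cdot{\rm unit},\qquad
h_1\circ\tau=\lambda(t,c)\,(h_2\circ\tau),$$
where $m\ge1$ and $\lambda(0,c)$ is nonconstant.

{\it The hypersurfaces.} Through $z_2=h_2\circ\tau$, the ring
$\C[[t,c]]$ is a free $\C[[z_2,c]]$-module of rank $m$. Let
$\chi(z_1,z_2,c)$ be the characteristic polynomial, in the variable
$z_1$, of multiplication by $h_1\circ\tau=z_2\lambda$. Modulo $z_2$,
multiplication by $\lambda(t,c)-\lambda(0,c)$ is nilpotent. Hence
$$\chi\equiv\big(z_1-\lambda(0,c)z_2\big)^m
\mod(z_1,z_2)^{m+1}.$$
The powers of $\lambda(0,c)$ are linearly independent over $\C$. By
Nakayama's lemma, the coefficients of $\chi$ as a series in $c$
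therefore generate $(z_1,z_2)^m$. So the coefficients of
$\chi(h(x),c)$ generate $(h_1,h_2)^m$.

Consider the holomorphic map
$$\xi(t,c,s)=\big(\psi(\tau(t,c),s),\,c\big)\in\C^n\times\C.$$
The form $dh_2$ kills the $V_j$ but not $\partial\tau/\partial t$. It
follows that $\xi$ has generic rank at least $n$. The nonzero series
$\chi(h(x),c)$ vanishes on $\xi$. By Lemma \ref{gab}, there is a {\it
convergent} series $\rho(x,c)=\sum_k\rho_k(x)c^k$ such that
$$\rho(\tau(t,c),c)=0,\qquad\chi(h(x),c)=\rho(x,c)\,\rho'(x,c),$$
with $\rho'$ formal. Let $J_C\subset\OO$ be generated by the $\rho_k$,
and let $J'\subset\hO$ be generated by the coefficients of $\rho'$.

{\it Invertibility.} Let $y\in K$, and let $a$ generate
$(h_1,h_2)^m\OO_{\widehat Y,y}$. For every discrete valuation $w$ which
is nonnegative on $\OO_{\widehat Y,y}$, Gauss' lemma gives
$$w(J_C)+w(J')=w(a).$$
By normality, $J_CJ'\OO_{\widehat Y,y}\subset(a)$. Taking $w$ centred
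at $y$ shows that equality holds. Hence $J_C\OO_{\widehat Y}$ is
invertible, and its local generator divides $a$.

{\it The curve $C$ is not contracted.} Let $\rho_0,\dots,\rho_l$
generate $J_C$. We can write
$$\rho(x,c)=\sum_{k=0}^l\rho_k(x)u_k(x,c),\qquad
u_k\equiv c^k\mod c^{l+1},$$
with $u_k$ formal. Suppose that the map
$[\rho_0:\dots:\rho_l]:\widehat Y\to\PP^l$ has a constant value
$[\gamma_0:\dots:\gamma_l]$ on $C$. Then
$$\rho_k\circ\tau=\delta\cdot\big(\gamma_k+O(t)\big),$$
where $\delta$ divides $(h_2\circ\tau)^m$ and so is nonzero. Divide the
identity $\rho(\tau(t,c),c)=0$ by $\delta$, and put $t=0$. We find
$\sum\gamma_ku_k(0,c)=0$. This forces all the $\gamma_k$ to vanish,
which is absurd.
\end{proof}

Let $J\subset\OO$ be the product of the ideals $J_C$. The map from
$\widehat Y$ to the blow-up of $J\hO$ is proper and birational, and it
is finite on $K$. It is therefore finite, and $\widehat Y$ is the
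normalised blow-up of $J\hO$.

Define $b:Y\to X$ as the normalised analytic blow-up of $J$. Since
$\OO$ is excellent, blow-up and normalisation commute with the base
change $\OO\to\hO$. So $Y$ and $\widehat Y$ have the same fibre $K$
over the origin, and the same completed local rings at its points. This
proves Proposition \ref{flat}.

\section{A counterexample in codimension three}

To prove Theorem \ref{thm2} we start from the space of leaves. It will
be a line bundle over a neighbourhood of a curve in a surface, chosen
so as to carry many formal functions and only constant holomorphic
ones. The notation of the previous Sections is no longer in force.

Take a cuspidal cubic in $\PP^2$, and blow up nine general points on
it. Call $T$ the resulting surface, $E\subset T$ the strict transform
of the cubic, and $\nu:\PP^1\to E$ its normalisation, which is a
bijection. The normal bundle $N=\OO_T(E)\vert_E$ is a nonzero element
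of ${\rm Pic}^0(E)\simeq\C$, so it is not torsion.

\begin{lemma}\label{concave}
On a connected neighbourhood of $E$, every holomorphic function is
constant, and every meromorphic function is algebraic over $\C(T)$.
\end{lemma}

\begin{proof}
A holomorphic function vanishing to finite order $k>0$ along $E$ would
give a nonzero section of $N^{-k}$, which is impossible. This proves
the first claim.

For the second we pass to an elliptic curve; compare Koike and Uehara
\cite{K-U}, who study the pseudoconcavity of such neighbourhoods. On a
neighbourhood retracting to $E$, the bundle $\OO_T(E)$ is topologically
trivial, so it has a sixth root. Form the cyclic covering of degree six
branched along $E$. Its only singularity is $\omega^6=y^2-x^3$, which
is resolved by an elliptic curve $C$ with $C^2=-1$. The strict
transform $E'$ of $\{\omega=0\}$ is a smooth rational curve, meeting
$C$ transversely at one point. The divisor $C+E'$ is numerically
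trivial, so $(E')^2=-1$.

Contract $E'$. The image $C_0$ of $C$ is a smooth elliptic curve with
$C_0^2=0$. Its normal bundle is invariant under an automorphism of
order six with a fixed point, and is therefore trivial. By Ueda's
theorems \cite{Ued}, a smooth compact curve with trivial normal bundle
either is the zero set of a holomorphic function on a neighbourhood, or
has a fundamental system of strongly pseudoconcave neighbourhoods. In
the first case the norm of that function would contradict the first
claim. So we are in the second case. By Andreotti's theorem \cite{And},
the meromorphic functions near $C_0$ then form a field of transcendence
degree at most two, and the Lemma follows.
\end{proof}

We next realise a neighbourhood of $E$ as the space of leaves of a
vector field on $(\C^3,0)$. Let $b:Y=B\times\C\to\C^3$ be the blow-up
of the third axis. Denote by $D$ its exceptional divisor, and put
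$K=b^{-1}(0)\simeq\PP^1$.

\begin{lemma}\label{map}
There is a holomorphic map $\Phi$ from a neighbourhood of $K$ in $Y$ to
$T$, equal to $\nu$ on $K$ and sending $D$ to $E$, with the following
property. For every $y\in K$, the fibre of $\Phi$ through $y$ is a
curve, and it contains points outside $D$, arbitrarily close to $y$, at
which $\Phi$ is a submersion.
\end{lemma}

\begin{proof}
We deform $\nu$ by flows on a negative line bundle, a device also used
in \cite{F-L}. Let $A$ be ample on $T$. Let $p:{\mathcal T}\to T$ be
the total space of $A^{-1}$, with local coordinates $z$ on $T$ and
$\eta$ on the fibres. Vector fields on ${\mathcal T}$ of the local form
$$\eta^k\big(v(z)\partial_z+a(z)\,\eta\partial_\eta\big)$$
will be said to have weight $k$. They are the sections of
${\mathcal A}\otimes A^k$, where ${\mathcal A}$ is the Atiyah bundle of
$A^{-1}$. For large $k$ this bundle is globally generated. So we can
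choose such a field $V$, with $k>0$, for which $v$ has no zero on $E$
and is not everywhere tangent to $E$.

Let $d=\deg\nu^*A$. As $B$ is the total space of $\OO_{\PP^1}(-1)$, the
map $\nu$ lifts to $\widetilde\nu:B\to{\mathcal T}$. In suitable local
coordinates, $\widetilde\nu(\lambda,x)=(\nu(\lambda),x^d)$. Let $u$ be
the coordinate on the second factor of $Y$. By homogeneity,
$$p\circ\exp(uV)\circ\widetilde\nu=\Psi(\lambda,w),\qquad w=x^{dk}u,$$
where $\Psi(\lambda,w)=p\big(\exp(wV)(\nu(\lambda),1)\big)$.

The curves $w\mapsto\Psi(\lambda,w)$ are regularly parametrised orbits
of $v$, and $E$ is not an orbit. Hence $\Psi$ is finite at each point
$(\lambda_0,0)$. It is a local biholomorphism there, except when
$\nu(\lambda_0)$ belongs to a finite set $E_0\subset E$. So there is an
integer $\mu\ge1$ such that, near every $(\lambda_0,0)$,
$$\big(|\lambda-\lambda_0|+|w|\big)^\mu\le
{\rm const}\cdot|\Psi(\lambda,w)-\nu(\lambda_0)|.$$

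Choose $k'>\mu k$, and fields $W_1,\dots,W_l$ of weight $k'$ which
generate ${\mathcal A}\otimes A^{k'}$. For small $\varepsilon\in\C^l$
set
$$\Phi=p\circ\exp\Big(\sum\varepsilon_jW_j\Big)\circ\exp(uV)\circ
\widetilde\nu.$$
This is defined on a fixed neighbourhood of $K$. Outside $D$ it is a
submersion with respect to $\varepsilon$. By Sard's theorem, we can fix
$\varepsilon$ so that the points of $E_0$ are regular values of $\Phi$
outside $D$.

Near $y=(\lambda_0,0,0)\in K$ we have
$$\Phi=\Psi(\lambda,w)+x^{dk'}\Theta(\lambda,w,x),$$
with $\Theta$ holomorphic. In the variables $(\lambda,w,x)$, the
equation $\Phi=\nu(\lambda_0)$ defines a curve which is finite over the
$x$-axis. On this curve $w=O(|x|^{dk'/\mu})$, so $u=w/x^{dk}$ tends to
$0$. Thus the part of the fibre outside $D$ is a curve accumulating at
$y$. The part inside $D$ is the curve $\{\lambda=\lambda_0\}$. Along
the first part $\Phi$ is a submersion near $y$: by the choice of
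$\varepsilon$ if $\nu(\lambda_0)\in E_0$, and because $d\Psi$ is
invertible otherwise.
\end{proof}

We may view $\Phi$ as a meromorphic map of rank two on $(\C^3,0)$. Let
$V_0$ be a nonzero holomorphic vector field on $(\C^3,0)$ tangent to
its fibres.

\begin{lemma}\label{desc}
Every meromorphic germ $g$ on $(\C^3,0)$ with $V_0g=0$ has the form
$G\circ\Phi$, with $G$ meromorphic on a neighbourhood of $E$.
\end{lemma}

\begin{proof}
Let $y\in K$ and $e=\Phi(y)$. Choose a function $\zeta$ such that
$(\Phi,\zeta)$ is finite at $y$. The characteristic polynomial of
$g\circ b$ with respect to this branched covering has meromorphic
coefficients. They do not depend on $\zeta$, since $g\circ b$ is
locally constant on the general fibre of $\Phi$. So $g\circ b$ is a
root of an irreducible polynomial over the field of meromorphic germs
on $(T,e)$.

Take a point of $\Phi^{-1}(e)$, close to $y$, where $\Phi$ is a
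submersion. There $g\circ b=G_e\circ\Phi$ for a meromorphic germ $G_e$
at $e$. This $G_e$ is a root of the same polynomial, which is therefore
linear. Hence $g\circ b=G_e\circ\Phi$ near $y$. Since $\Phi$ is open
and $K\to E$ is a homeomorphism, the germs $G_e$ glue along $E$.
\end{proof}

Choose germs of smooth curves $Z_1,Z_2\subset T$, transverse to $E$ at
two distinct smooth points, with $Z_1$ {\it not contained in any
algebraic curve}. Let $g_i$ be an equation on $(\C^3,0)$ of the divisor
$b_*\Phi^*Z_i$. Since $\Phi^*Z_i\cdot K=1$ and $D\cdot K=-1$, the
divisor of $g_i\circ b$ is $\Phi^*Z_i+D$. So $\theta=g_1^2/g_2$
satisfies
\begin{equation}\label{theta}
{\rm div}(\theta\circ b)=\Phi^*(2Z_1-Z_2)+D.
\end{equation}
On $\C^n=\C^3\times\C^{n-3}$, with coordinates $r_1,\dots,r_{n-3}$ on
the second factor, consider the holomorphic vector field
$${\mathcal V}=g_1g_2\Big(V_0-\frac{V_0\theta}{\theta}
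\sum_jr_j\partial_{r_j}\Big).$$
It kills the functions $r_j\theta$, and all functions pulled back by
$\Phi$. We claim that it satisfies Theorem \ref{thm2}.

Let us construct the formal first integrals. Near $E$, put
$L=\OO(6Z_1-3Z_2)$. It has degree three on $E$, which has arithmetic
genus one. Hence, for all $j\ge0$,
$$H^1(E,L\otimes N^{-j})=0,\qquad\dim H^0(E,L\otimes N^{-j})=3.$$
So every section of $L$ on an infinitesimal neighbourhood of $E$
extends to a formal section along $E$. Choose formal sections
$s_0,s_1$ with linearly independent restrictions to $E$, and a formal
section $s_2$ vanishing exactly to first order along $E$. Then
$s_1/s_0$ and $s_2/s_0$ give formal coordinates at a general point of
$E$.

Regard the $s_i$ as formal meromorphic functions. By \eqref{theta},
$$H_i=(s_i\circ\Phi)\,\theta^3$$
is a regular formal function along $K$. By the theorem on formal
functions, it is a formal power series on $(\C^3,0)$. The $n-1$ series
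$$H_1r_1^3,\qquad H_2r_1^3,\qquad H_0r_j^3\quad(1\le j\le n-3)$$
are killed by ${\mathcal V}$. They are independent, because $H_1/H_0$
and $H_2/H_0$ are independent and do not involve the $r_j$.

Finally, let $\sum_\alpha I_\alpha r^\alpha$ be a holomorphic first
integral of ${\mathcal V}$, with $I_\alpha$ holomorphic on $(\C^3,0)$.
By the form of ${\mathcal V}$, each term is a first integral. So
$I_\alpha\theta^{-|\alpha|}$ is killed by $V_0$, and Lemma \ref{desc}
gives
$$I_\alpha\theta^{-|\alpha|}=G_\alpha\circ\Phi.$$
Outside $D$, the left side has poles only on $\Phi^{-1}(Z_1)$. Every
point of $E$ is the image of a point outside $D$ where $\Phi$ is a
submersion. Hence the only possible polar curve of $G_\alpha$ near $E$
is $Z_1$.

By Lemma \ref{concave}, the poles of $G_\alpha$ lie on an algebraic
curve. By the choice of $Z_1$ there are none, and the same Lemma shows
that $G_\alpha$ is constant. Thus $I_\alpha$ is a constant multiple of
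$\theta^{|\alpha|}$. Since $\theta$ has a pole along $\{g_2=0\}$, we
conclude that $I_\alpha=0$ for $\alpha\neq0$, and that $I_0$ is
constant. This proves Theorem \ref{thm2}.

\end{document}
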